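\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{subsec}[theorem]{}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Mor}{\mathrm{Mor}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\ssu}{\mathrm{ssu}}
\newcommand{\Cbar}{\overline{C}}
\newcommand{\eps}{\varepsilon}

\title[Morphisms from an affine curve]{The space of morphisms from an affine curve\\ to a homogeneous space or a flexible variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

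\begin{document}

\begin{abstract}
Let $C$ be a smooth affine curve over $\C$ and let $X$ be a smooth quasi-projective variety. We compare the space of morphisms $C\to X$ with the space of continuous maps. If $X$ is a homogeneous space of a connected linear algebraic group, with arbitrary stabilizer, the inclusion is a weak homotopy equivalence onto a union of components, which we determine. All components occur if and only if $C$ is rational or $\pi_1(X)$ is finite. For $C=\Gm$, this extends Quillen's theorem on polynomial loops from groups to all homogeneous spaces. The inclusion is also a weak equivalence if $X$ is simply connected, quasi-affine and algebraically elliptic in the sense of Gromov.
\end{abstract}

\maketitle

\section{Introduction}

Quillen, and Garland and Raghunathan \cite{GR}, showed that the polynomial loops in a semisimple group form a space with the homotopy type of the space of all loops; see \cite[\S\,8.6]{PS}. Mitchell \cite{Mi} gives Quillen's proof and its version for compact symmetric spaces. Teleman \cite{Te} replaced $\Gm$ by any smooth affine curve, the target being a simply connected semisimple group. For targets with an algebraic spray, the approximation theorems of Gromov \cite{Gr} and Forstneri\v c \cite[Thm.~3.1]{Fo1} produce many morphisms from affine curves; see Forstneri\v c and L\'arusson \cite{FL}. These theorems approximate a given homotopy, but the approximation need not end at the prescribed morphism. So they leave open whether two homotopic morphisms can be joined through morphisms of bounded degree, and the same question for families. We answer these questions for all homogeneous spaces of linear groups and for all simply connected quasi-affine varieties with a spray.

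\begin{subsec}\label{ss:Mor}
Varieties are irreducible, quasi-projective and defined over $\C$. We identify them with their spaces of complex points. Throughout, $C=\Cbar\smallsetminus\Sigma$, where $\Cbar$ is a smooth projective curve and $\Sigma$ is finite and nonempty.

Let $X\subset\PP^M$ be a smooth variety. We write $\Map(C,X)$ for the space of continuous maps with the compact-open topology. The \emph{degree} of a morphism $C\to X$ is the degree of its extension $\Cbar\to\PP^M$. Let $\Mor_d(C,X)\subset\Map(C,X)$ be the subspace of morphisms of degree at most $d$, and set
$$\Mor(C,X)=\varinjlim_d\ \Mor_d(C,X),$$
with the inductive limit topology. Thus a continuous map from a compact space to $\Mor(C,X)$ is a continuous family of morphisms \emph{of bounded degree}. The topology does not depend on the embedding of $X$. For affine $X$ it is the usual topology of the ind-variety of morphisms.
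\end{subsec}

\begin{notation}\label{not}
Let $X=G/H$, where $G$ is a connected linear algebraic group and $H$ is any closed subgroup. Let $G^\ssu$ be the subgroup generated by the unipotent elements of $G$. It is closed, connected and normal, and $G/G^\ssu$ is a torus. Hence $Z=G/G^\ssu H$ is a torus. We denote by $p\colon X\to Z$ the projection.
\end{notation}

\begin{theorem}[Theorem \ref{thm:hom-bis}]\label{thm:hom}
Let $X$ be a homogeneous space of a connected linear algebraic group. The inclusion $\Mor(C,X)\to\Map(C,X)$ is a weak homotopy equivalence onto the union of the components consisting of the maps $f$ such that $p\circ f$ is homotopic to a morphism $C\to Z$.
\end{theorem}

\begin{corollary}[Corollary \ref{cor:hom-bis}]\label{cor:hom}
Let $X$ be as in Theorem \ref{thm:hom}.

\textup{(a)} The inclusion $\Mor(C,X)\to\Map(C,X)$ is a weak homotopy equivalence if and only if $C$ is rational or $\pi_1(X)$ is finite.

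\textup{(b)} The space $\Mor(\Gm,X)$ has the weak homotopy type of the free loop space of $X$. Its path components correspond bijectively to the conjugacy classes of $\pi_1(X)$.
\end{corollary}

For $X=G$ we recover the theorems of Quillen and Teleman, which are not used in the proof. The surjectivity on components in (b) is due to Borovoi and Demarche \cite[Prop.~2.2]{BD}.

\begin{subsec}\label{ss:spray}
By a \emph{spray} on a smooth variety $X$ we mean a morphism $s\colon X\times\A^N\to X$ such that, for every $y\in X$, we have $s(y,0)=y$ and the derivative $\partial_v s(y,0)\colon\C^N\to T_yX$ is onto. Gromov's algebraic ellipticity \cite{Gr} allows any vector bundle in place of $X\times\A^N$. On a quasi-affine variety vector bundles are globally generated, so the two conditions agree. Smooth flexible affine varieties have sprays \cite{AFKKZ}, and so do complements of closed subsets of codimension at least $2$ in $\A^n$ \cite{Gr}.

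Let $\Map^0(C,X)$ be the set of maps sending a small circle around each point of $\Sigma$ to a null-homotopic loop. It is a union of components of $\Map(C,X)$. Let $\Mor^0(C,X)$ be its preimage in $\Mor(C,X)$.
\end{subsec}

\begin{theorem}[Theorem \ref{thm:spray-bis}]\label{thm:spray}
Let $X$ be a smooth variety with a spray. Then $\Mor^0(C,X)\to\Map^0(C,X)$ is a weak homotopy equivalence. In particular, if $X$ is simply connected, then so is $\Mor(C,X)\to\Map(C,X)$.
\end{theorem}

We do not know whether the conclusion holds on the remaining components when $X$ has a spray but is neither simply connected nor homogeneous. Some restriction on the source is necessary; see L\'arusson and Truong \cite{LT}. For example, every morphism $\Gm^3\to\mathrm{SL}_2$ is zero on $H^3$, because the weights are $6$ and $4$, whereas a continuous map need not be.

The proof takes place at the points of $\Sigma$. A meromorphic loop close to an orbit of $\Gm$ is corrected so that it extends to a morphism from $\Gm$. Rescaling the variable then contracts it to that orbit, with bounded degree. For a group, the correction is the Birkhoff factorization, and the rescaling is the contraction of the big cell used in \cite[\S\,8.6]{PS}. Composition and gluing of sprays are techniques of Gromov \cite{Gr} and Forstneri\v c \cite[\S\,5.9]{Fo2}; we prove the versions we need.

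The article is organized as follows. In \S\,\ref{s:tame} we express boundedness of the degree by a local condition. In \S\,\ref{s:aux} we introduce an auxiliary fibration and the loops given by orbits of $\Gm$. In \S\,\ref{s:disc} we treat the punctured disc. In \S\,\ref{s:curve} we prove Theorems \ref{thm:hom} and \ref{thm:spray} and Corollary \ref{cor:hom}.

\section{Tame families}\label{s:tame}

This section contains the estimate that bounds the degree in our constructions.

\begin{subsec}\label{ss:W}
Let $S=\{|z|=1\}$ and $\Delta^*=\{0<|z|\le1\}$. Let $W$ be the Sobolev space of functions on $S$ with square-integrable derivative. It is a Hilbert space, it embeds continuously in $C^0(S)$, and composition with a smooth map is a smooth operation on it. We have $W=W^+\oplus W^-$, where $W^+$ and $W^-$ are the closed spans of the $z^j$ with $j\ge0$ and $j<0$ respectively. Elements of $W^+$ extend holomorphically to $|z|<1$. Elements of $W^-$ extend holomorphically to $|z|>1$ and vanish at $\infty$. A \emph{loop} in a variety $X\subset\PP^M$ is a map $S\to X$ of class $W$. Distances are measured using a smooth embedding of $\PP^M$ in a Euclidean space.

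A \emph{disc map} is a continuous map $\varphi\colon\Delta^*\to X$, holomorphic in the interior, whose restriction to $S$ is a loop. Families are parametrized by compact metric spaces. A family of loops is required to be continuous in $W$. A family of disc maps is required to be continuous in $W$ on $S$, and for locally uniform convergence on $\Delta^*$.

We call a family $(\varphi_x)$ of disc maps \emph{tame} if the Fubini--Study areas of the $\varphi_x$ over $0<|z|\le\frac12$ are bounded.
\end{subsec}

\begin{subsec}\label{ss:degree}
A holomorphic map of finite area from a punctured disc to $\PP^M$ extends over the puncture. The area of a morphism $\Cbar\to\PP^M$ is proportional to its degree. Choose a coordinate disc at each point of $\Sigma$. Then a continuous family of holomorphic maps $C\to X$ is a family of morphisms of bounded degree if and only if it is tame on each of these discs.
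\end{subsec}

\begin{lemma}\label{lem:tame}
Let $\Phi\colon X\to X'$ be a morphism of varieties. If $(\varphi_x)$ is a tame family in $X$, then $(\Phi\circ\varphi_x)$ is a tame family in $X'$.
\end{lemma}

\begin{proof}
Suppose not. Then there is a convergent sequence $\varphi_k\to\varphi$ in the family such that the areas of $\Phi\circ\varphi_k$ tend to infinity. They stay bounded over $\frac14\le|z|\le\frac12$, so they tend to infinity over $|z|\le\frac14$.

Extend $\varphi_k$ over $0$ as a map to $\PP^M$. Lift it on $|z|\le\frac12$ to a holomorphic map $F_k$ with values in $\C^{M+1}\smallsetminus0$. After multiplying by an invertible holomorphic function, we may assume that $\|F_k\|=1$ on $|z|=\frac12$. Then $-\log\|F_k\|\ge0$ is, up to a constant factor, the Green potential of the area measure of $\varphi_k$. It is therefore bounded in $L^1$. By Montel's theorem, a subsequence of $(F_k)$ converges on $|z|<\frac12$ to a holomorphic map $F$, and $F\not\equiv0$ by the $L^1$ bound.

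Choose $z_0$ with $0<|z_0|<\frac14$ and $F(z_0)\ne0$. Then $F(z_0)$ represents the point $\varphi(z_0)\in X$. Near this point, $\Phi$ is given by a vector $P$ of forms of the same degree, with $P(F(z_0))\ne0$. For large $k$, the map $P(F_k)$ represents $\Phi\circ\varphi_k$ outside its zeros. The subharmonic functions $\log\|P(F_k)\|$ are uniformly bounded above, and they are bounded below at $z_0$. By the Poisson--Jensen formula, their Riesz masses on $|z|\le\frac14$ are bounded. These masses bound the areas of $\Phi\circ\varphi_k$, a contradiction.
\end{proof}

\begin{subsec}\label{ss:examples}
A pair of tame families is a tame family in the product. A family of disc maps that extends to a continuous family of holomorphic maps of the whole disc into $X$ is tame. So is the single map $z\mapsto z\in\Gm$. By Lemma \ref{lem:tame}, it follows that for fixed $m$ every continuous family in $(z^{-m}W^+)^N$ is a tame family in $\A^N$.
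\end{subsec}

\section{The auxiliary fibration and orbit loops}\label{s:aux}

In this section we set up a framework that covers Theorems \ref{thm:hom} and \ref{thm:spray} together.

\begin{subsec}\label{ss:data}
From now on, $X$ is a smooth variety equipped with the following data:
\begin{enumerate}
\item[(i)] a smooth morphism $p\colon X\to Z$ onto a torus, with connected fibres;
\item[(ii)] an isogeny of tori $Q\to Z$ and an action of $Q$ on $X$ for which $p$ is equivariant;
\item[(iii)] a morphism $s\colon X\times\A^N\to X$ with $s(y,0)=y$ and $p(s(y,v))=p(y)$, such that $\partial_vs(y,0)$ maps $\C^N$ onto $\ker dp_y$ for all $y$.
\end{enumerate}
By (ii), $p$ is a topological fibre bundle. A map $f$ to $X$ lies \emph{over} $\psi$ if $p\circ f=\psi$.

A variety with a spray carries such data, with $Z=Q=1$.

For a homogeneous space, take $p$ as in Notation \ref{not}. Its fibres are the orbits of $G^\ssu$. A maximal torus of $G$ maps onto $Z$, so it contains a torus $Q$ as in (ii). The Lie algebra of $G^\ssu$ is spanned by nilpotent elements $\xi_1,\dots,\xi_N$, and we put
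$$s(y,v)=\exp(v_1\xi_1)\cdots\exp(v_N\xi_N)\,y.$$
\end{subsec}

\begin{subsec}\label{ss:theta}
There is a smooth map $\theta$ with values in $\C^N$, defined on a neighbourhood of $\{(y,y,0)\}$ in $(X\times_ZX)\times\C^N$, such that
\begin{equation}\label{eq:theta}
s\bigl(y',\theta(y,y',v)\bigr)=s(y,v),\qquad\theta(y,y,v)=v.
\end{equation}
Indeed, by (iii) and the implicit function theorem, the equation $s(y',v+\eta)=s(y,v)$ has a unique small solution $\eta$ orthogonal to the kernel of $\partial_vs(y',0)$. Take $\theta=v+\eta$.

Put $\rho(y,y')=\theta(y',y,0)$. For nearby points $y,y'$ of one fibre we have
\begin{equation}\label{eq:rho}
s\bigl(y,\rho(y,y')\bigr)=y',\qquad\rho(y,y)=0.
\end{equation}
Let $g$ be a family of loops, and let $g'$ be a sufficiently uniformly close family with the same projection to $Z$. Then $s(g,t\rho(g,g'))$, $0\le t\le1$, is a homotopy from $g$ to $g'$. It preserves the projection and is stationary wherever $g=g'$.
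\end{subsec}

\begin{subsec}\label{ss:orbit}
Let $\lambda\colon\Gm\to Z$ be a cocharacter. A morphism $\gamma\colon\Gm\to X$ is an \emph{orbit loop over $\lambda$} if there are an algebraic action $\nu$ of $\Gm$ on $X$, an integer $n\ge1$ and a point $y_0\in p^{-1}(1)$ such that
$$\gamma(w^n)=\nu(w)y_0,\qquad p(\nu(w)y)=\lambda(w^n)\,p(y)\qquad(w\in\Gm,\ y\in X).$$
If $Z=1$, a constant loop is an orbit loop, for the trivial action.
\end{subsec}

The first paragraph of the next proof is the argument of \cite[Prop.~2.2]{BD}.

\begin{lemma}\label{lem:orbit}
Let $X=G/H$. Every loop over a cocharacter $\lambda$ is homotopic, through loops over $\lambda$, to an orbit loop.
\end{lemma}

\begin{proof}
Let $y_0$ be the class of $1$ and let $\alpha\in\pi_1(X,y_0)$. The unipotent elements of $H$ lie in $H^0$. So the image of $\alpha$ in $\pi_0(H)$ is represented by a semisimple element $h\in H$. Choose a maximal torus $T\subset G$ containing $h$, and put $T'=T/(T\cap H)$. There is $\beta\in\pi_1(T')$ whose image in $\pi_0(T\cap H)$ is the class of $h$. The image of $\beta$ in $\pi_1(X,y_0)$ differs from $\alpha$ by an element coming from $\pi_1(G)$. Since $\pi_1(T)\to\pi_1(G)$ is onto, $\alpha$ comes from $\pi_1(T')$, that is, from a cocharacter $\mu$ of $T'$.

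Some power $\mu^n$ lifts to a cocharacter $\nu$ of $T$. Thus $\gamma(z)=\mu(z)y_0$ is an orbit loop representing $\alpha$.

Now let $g$ be a loop over $\lambda$. The fibres of $p$ are connected, so we may assume $g(1)=y_0$. Take $\gamma$ as above for the class of $g$. The cocharacters $p\circ\gamma$ and $\lambda$ are homotopic, hence equal. A based homotopy from $g$ to $\gamma$ projects to a closed path in the based loop space of $Z$, whose components are contractible. By homotopy lifting, we may choose the homotopy over $\lambda$. Smoothing it along the fibres, with its ends fixed, makes it continuous in $W$.
\end{proof}

\section{The punctured disc}\label{s:disc}

In this section we prove the local form of our theorems, Proposition \ref{prop:disc}. We fix a cocharacter $\lambda$ of $Z$. All loops and disc maps in $X$ lie over $\lambda$.

\begin{lemma}\label{lem:lift}
Let $(\varphi_x)_{x\in K}$ be a tame family and let $K_0\subset K$ be closed. Let $(h_{x,t})$ be a family of loops parametrized by $K\times[0,1]$, with $h_{x,t}=\varphi_x|_S$ whenever $t=0$ or $x\in K_0$. For every $\eps>0$ there is a tame family $(\varphi_{x,t})$, with $\varphi_{x,t}=\varphi_x$ whenever $t=0$ or $x\in K_0$, such that $\varphi_{x,t}|_S$ is $\eps$-close to $h_{x,t}$ in $W$ for all $x,t$.
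\end{lemma}

\begin{proof}
Choose a fine subdivision $0=t_0<\dots<t_m=1$ and put
$$q_j(x,t)=\rho\bigl(h_{x,\min(t,t_{j-1})},\,h_{x,\min(t,t_j)}\bigr)\in W^N.$$
These functions vanish for $t=0$ and for $x\in K_0$. By \eqref{eq:rho}, on $S$ we have
$$h_{x,t}=s\bigl(\cdots s(s(\varphi_x,q_1),q_2)\cdots,q_m\bigr).$$
Replace each $q_j$ by its Fourier partial sum of order $d$, which is a Laurent polynomial in $z$. The right-hand side then defines a disc map $\varphi_{x,t}$. This family is tame by \S\,\ref{ss:examples} and Lemma \ref{lem:tame}. Fourier partial sums converge uniformly on compact subsets of $W$, so any large $d$ will do.
\end{proof}

The next lemma is the main step. Its constant $\delta$ does not depend on the areas of the maps.

\begin{lemma}\label{lem:contract}
Let $\gamma$ be an orbit loop and let $\eps>0$. There is $\delta>0$ with the following property. Let $(\varphi_x)_{x\in K}$ be a tame family whose restrictions to $S$ are $\delta$-close to $\gamma$ in $W$. Then there is a tame family $(\varphi_{x,t})$, $0\le t\le1$, uniformly $\eps$-close to $\gamma$ on $S$, with $\varphi_{x,0}=\varphi_x$ and $\varphi_{x,1}=\gamma$.
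\end{lemma}

\begin{proof}
\emph{Coordinates along $\gamma$.}
Let $\nu,n,y_0$ be as in \S\,\ref{ss:orbit}. Through $\nu$, the group of $n$-th roots of unity acts on the fibre $Y=p^{-1}(1)$ and fixes $y_0$. Choose a basis $e_1,\dots,e_r$ of $T_{y_0}Y$ on which a root $\zeta$ acts by $\zeta^{a_1},\dots,\zeta^{a_r}$, with $0\le a_i<n$. By averaging a chart, choose an equivariant biholomorphism $\chi$ from a neighbourhood of $0$ in $T_{y_0}Y$ to a neighbourhood of $y_0$, with $d\chi_0=\mathrm{id}$. For $|z|\ge\frac12$ and small $v\in\C^r$, put
$$e(z,v)=\nu(w)\,\chi\Bigl(\sum_iv_i\,w^{-a_i}e_i\Bigr),\qquad w^n=z.$$
By equivariance, this does not depend on the choice of $w$. The map $e(z,\cdot)$ is a chart of the fibre $p^{-1}(\lambda(z))$ centred at $\gamma(z)$.

The vectors $\partial_{v_i}e(z,0)=w^{-a_i}d\nu(w)e_i$ form an algebraic frame of $\gamma^*\ker dp$ on $\Gm$. Since $\Gm$ is affine, condition (iii) gives an $N\times r$ matrix $B(z)$ of Laurent polynomials with
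$$\partial_vs(\gamma(z),0)\,B(z)=\partial_ve(z,0).$$

\emph{Extension to $\Gm$.}
For $z\in S$ and small $u,q\in\C^r$, define $\Psi(z,u,q)\in\C^r$ by
$$s\bigl(e(z,u),B(z)q\bigr)=e\bigl(z,\Psi(z,u,q)\bigr).$$
Then $\Psi(z,0,0)=0$ and $\partial_q\Psi(z,0,0)=\mathrm{id}$. Given a small $u\in W^r$, consider the equation
\begin{equation}\label{eq:Birkhoff}
\Psi(z,u(z),q(z))=v(z),\qquad q\in(W^+)^r,\quad v\in(W^-)^r.
\end{equation}
Its linearization in $(q,v)$ at the origin is $(q,v)\mapsto q-v$, an isomorphism onto $W^r$. By the implicit function theorem, \eqref{eq:Birkhoff} has a unique small solution. It depends continuously on $u$ and vanishes for $u=0$.

Write $\varphi_x(z)=e(z,u_x(z))$ on $S$, and let $(q_x,v_x)$ be the solution for $u_x$. The family
\begin{equation}\label{eq:first}
s\bigl(\varphi_x(z),\,tB(z)q_x(z)\bigr),\qquad0\le t\le1,
\end{equation}
is tame by \S\,\ref{ss:examples} and Lemma \ref{lem:tame}. Define
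$$\varphi'_x(z)=\begin{cases}s\bigl(\varphi_x(z),B(z)q_x(z)\bigr)&\text{if }0<|z|\le1,\\ e(z,v_x(z))&\text{if }|z|\ge1.\end{cases}$$
The second formula makes sense by the maximum principle. The two formulas agree on $S$ by \eqref{eq:Birkhoff}, so $\varphi'_x$ is holomorphic on $\C^\times$ by Morera's theorem. For $|w|\ge1$ we have
\begin{equation}\label{eq:outer}
\varphi'_x(w^n)=\nu(w)\,b_x(w),\qquad b_x(w)=\chi\Bigl(\sum_iv_{x,i}(w^n)\,w^{-a_i}e_i\Bigr).
\end{equation}
The maps $b_x$ form a continuous family, holomorphic at $w=\infty$, with $b_x(\infty)=y_0$. By Lemma \ref{lem:tame}, applied to the action morphism in the coordinate $1/w$, the family $(\varphi'_x)$ is tame at $\infty$ as well as at $0$. By \S\,\ref{ss:degree}, it is a family of morphisms $\Gm\to X$ of bounded degree.

\emph{Rescaling.}
For $0<\tau\le1$, put
$$\varphi'_{x,\tau}(z)=\nu(\tau)\,\varphi'_x(z/\tau^n),$$
and put $\varphi'_{x,0}=\gamma$. These maps lie over $\lambda$. On the members of a finite open cover of $\Gm\times X$, the action $\nu$ is given by forms in the coordinates of $X$, of degree at most some $c$. Hence $\deg\varphi'_{x,\tau}\le c\deg\varphi'_x$ for all $\tau>0$.

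For $|w|\ge\tau$, formula \eqref{eq:outer} gives
\begin{equation}\label{eq:scaled}
\varphi'_{x,\tau}(w^n)=\nu(w)\,b_x(w/\tau).
\end{equation}
As $\tau\to0$, this tends to $\gamma(w^n)$ locally uniformly on $\C^\times$, and uniformly in $x$. So the family $(\varphi'_{x,\tau})$ is continuous on $K\times[0,1]$. Its degree is bounded, so it is tame.

Follow \eqref{eq:first} from $t=0$ to $t=1$, and then $\varphi'_{x,\tau}$ from $\tau=1$ to $\tau=0$. This joins $\varphi_x$ to $\gamma$. If $\delta$ is small, then $q_x$ and $v_x$ are small, and $b_x$ is close to $y_0$ on the whole of $|w|\ge1$. By \eqref{eq:first} and \eqref{eq:scaled}, the homotopy stays $\eps$-close to $\gamma$ on $S$.
\end{proof}

We write $D$ for a closed ball of any dimension $k\ge0$, and $\partial D$ for its boundary.

\begin{proposition}\label{prop:disc}
Let $(h_x)_{x\in D}$ be a family of loops homotopic over $\lambda$ to an orbit loop $\gamma$. Let $(\varphi_x)_{x\in\partial D}$ be a tame family with $\varphi_x|_S=h_x$. For every $\eps>0$, it extends to a tame family $(\varphi_x)_{x\in D}$ such that $\varphi_x|_S$ is $\eps$-close to $h_x$ in $W$ for all $x$.
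\end{proposition}

\begin{proof}
By Lemma \ref{lem:lift} with $(K,K_0)=(D,\partial D)$, it suffices to find a tame extension whose restriction to $S$ is homotopic to $h$ relative to $\partial D$. If $k=0$, take $\gamma$. Assume $k\ge1$.

Choose a homotopy $(h_{x,t})$, $x\in D$, from $h$ to the constant family $\gamma$. View $D$ as $\partial D\times[0,2]$ with $\partial D\times\{2\}$ collapsed to a point. The family
$$g_{x,t}=h_{x,\min(t,1)},\qquad x\in\partial D,\quad0\le t\le2,$$
is then parametrized by $D$, and it is homotopic to $h$ relative to $\partial D$.

Lemma \ref{lem:lift} with $(K,K_0)=(\partial D,\emptyset)$ gives a tame family $(\varphi_{x,t})$, $0\le t\le1$, that starts at $\varphi_x$ and is as close to $g_{x,t}$ in $W$ as we wish. In particular, $\varphi_{x,1}$ is as close to $\gamma$ as we wish. By Lemma \ref{lem:contract}, we can continue the family over $1\le t\le2$ so that it ends at $\gamma$ and stays uniformly close to $\gamma$ on $S$. This is a tame family over $D$ extending $(\varphi_x)$. On $S$ it is uniformly close to $g$, and it equals $g$ over $\partial D$. By \S\,\ref{ss:theta}, its restriction to $S$ is homotopic to $g$ relative to $\partial D$.
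\end{proof}

\section{Affine curves}\label{s:curve}

In this section we glue the maps of \S\,\ref{s:disc} into $C$ and prove the results of the introduction.

\begin{subsec}\label{ss:R}
Choose disjoint coordinate discs $|z|<2$ in $\Cbar$, centred at the points of $\Sigma$. Let $R\subset C$ be the complement of the discs $|z|<1$. It is a compact deformation retract of $C$. Let $W(R)$ be the space of functions that are continuous on $R$, holomorphic in its interior and of class $W$ on $\partial R$. By the maximum principle, it is a closed subspace of $W^\Sigma$.

We claim that there are $m\ge0$ and a bounded linear operator $A\colon W^\Sigma\to W(R)$ such that
\begin{equation}\label{eq:A}
A\xi-\xi\in(z^{-m}W^+)^\Sigma\qquad\text{for all }\xi\in W^\Sigma.
\end{equation}
Take $m$ with $H^1(\Cbar,\mathcal O(m\Sigma))=0$. The component $\xi^-$ of $\xi$ is holomorphic on the annuli $1<|z|<2$. By Mayer--Vietoris, $\xi^-=a-a'$ there, where $a$ is holomorphic in the interior of $R$ and $z^ma'$ is holomorphic on the discs $|z|<2$. Then $a\in W(R)$ and $a-\xi=a'-\xi^+\in(z^{-m}W^+)^\Sigma$. Thus the difference map $W(R)\oplus(z^{-m}W^+)^\Sigma\to W^\Sigma$ is onto. A bounded surjection of Hilbert spaces has a bounded right inverse, which proves the claim.
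\end{subsec}

\begin{lemma}\label{lem:glue}
Let $\psi\colon C\to Z$ be a morphism, let $(f_x)_{x\in K}$ be a continuous family of holomorphic maps $C\to X$ over $\psi$, and let $\eps>0$. There is $\delta>0$ with the following property. At each point of $\Sigma$, let $(\varphi_x)_{x\in K}$ be a tame family of disc maps over $\psi$, with $\varphi_x|_S$ $\delta$-close to $f_x|_S$ in $W$. Then there is a continuous family $(f'_x)$ of morphisms $C\to X$ of bounded degree such that:
\begin{enumerate}
\item[(a)] $f'_x=s(f_x,v_x)$ on $R$, for a continuous family $v_x\in W(R)^N$ of norm less than $\eps$;
\item[(b)] $v_x=0$ and $f'_x=f_x$ for every $x$ such that $\varphi_x=f_x$ on all the discs.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\partial R$, consider the equation
\begin{equation}\label{eq:fixed}
\xi=A\xi-\theta(f_x,\varphi_x,A\xi),\qquad\xi\in(W^\Sigma)^N.
\end{equation}
The right-hand side is smooth in $(f_x,\varphi_x,\xi)$. By \eqref{eq:theta}, it vanishes identically in $\xi$ when $\varphi_x=f_x$. The $f_x$ form a compact family. So for small $\delta$ the implicit function theorem gives a unique small solution $\xi_x$. It is continuous in $x$, tends to $0$ uniformly with $\delta$, and vanishes when $\varphi_x=f_x$.

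Put $v_x=A\xi_x$ and $q_x=A\xi_x-\xi_x$. By \eqref{eq:fixed} we have $q_x=\theta(f_x,\varphi_x,v_x)$. Hence $s(\varphi_x,q_x)=s(f_x,v_x)$ on $\partial R$. By \eqref{eq:A}, $q_x$ extends to the punctured discs, with poles of order at most $m$. Define $f'_x$ as $s(f_x,v_x)$ on $R$ and as $s(\varphi_x,q_x)$ on the punctured discs. By Morera's theorem, this is a continuous family of holomorphic maps on $C$. It is tame at each point of $\Sigma$ by \S\,\ref{ss:examples} and Lemma \ref{lem:tame}. We conclude by \S\,\ref{ss:degree}.
\end{proof}

\begin{subsec}\label{ss:Oka}
We use Gromov's Oka principle in the following form; see \cite[\S\,4.5]{Gr} and \cite[Thm.~6.2.2]{Fo2}. \emph{Let $E\to C$ be a surjective holomorphic submersion onto a Stein manifold, with a fibre-preserving holomorphic spray $E\times\C^N\to E$ that is submersive onto the fibres along $E\times0$. Then every family of continuous sections parametrized by $D$ and holomorphic over $\partial D$ is homotopic, relative to $\partial D$, to a family of holomorphic sections.} By (iii), this applies to $E=C\times_ZX$ for every morphism $\psi\colon C\to Z$.
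\end{subsec}

\begin{proposition}\label{prop:main}
Let $(f_x)_{x\in D}$ be a continuous family in $\Map(C,X)$ whose restriction to $\partial D$ is a family of morphisms of bounded degree. Assume one of the following:
\begin{enumerate}
\item[(a)] $X$ is homogeneous and the $p\circ f_x$ are homotopic to a morphism $\psi\colon C\to Z$;
\item[(b)] $Z=1$ and the $f_x$ lie in $\Map^0(C,X)$.
\end{enumerate}
Then $(f_x)$ is homotopic, relative to $\partial D$, to a family of morphisms of bounded degree.
\end{proposition}

\begin{proof}
In case (b), let $\psi$ be the constant map. We first reduce to the case where all $f_x$ lie over $\psi$.

A null-homotopic unit on $C$ has order $0$ at each point of $\Sigma$, so it is constant. Hence the morphisms homotopic to $\psi$ are the translates $c\psi$, $c\in Z$. As $Z$ is aspherical, $c\mapsto c\psi$ is a weak equivalence from $Z$ to the component of $\psi$ in $\Map(C,Z)$. By homotopy lifting along $p$, we may therefore deform the family, relative to $\partial D$, so that $p\circ f_x=c_x\psi$. Lift $x\mapsto c_x$ to a continuous map $x\mapsto\tilde c_x\in Q$. By Lemma \ref{lem:tame}, multiplication by $\tilde c_x^{\pm1}$ preserves families of bounded degree. So it suffices to treat the family $\tilde c_x^{-1}f_x$, which lies over $\psi$.

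By \S\,\ref{ss:Oka}, we may now also assume that all $f_x$ are holomorphic.

Fix a point of $\Sigma$. On its coordinate disc, $\psi(z)=\lambda(z)u(z)$, where $\lambda$ is a cocharacter and $u$ is a holomorphic map from the whole disc to $Z$. Lift $u$ to a holomorphic map $\tilde u$ with values in $Q$. Multiplication by $\tilde u^{\pm1}$ preserves tame families, by Lemma \ref{lem:tame}. The loops $h_x=\tilde u^{-1}f_x|_S$ lie over $\lambda$. They are homotopic over $\lambda$ to an orbit loop, by Lemma \ref{lem:orbit} in case (a) and by hypothesis in case (b).

Apply Proposition \ref{prop:disc} to $(h_x)_{x\in D}$ and the tame family $(\tilde u^{-1}f_x)_{x\in\partial D}$, and multiply the result by $\tilde u$. We obtain a tame family $(\varphi_x)_{x\in D}$ over $\psi$. It equals $f_x$ for $x\in\partial D$, and on $S$ it is as close to $f_x$ in $W$ as we wish.

Do this at every point of $\Sigma$ and apply Lemma \ref{lem:glue}. We get a family $(f'_x)$ of morphisms of bounded degree, with $f'_x=f_x$ for $x\in\partial D$. On $R$, the formula $s(f_x,tv_x)$ is a homotopy from $f$ to $f'$ relative to $\partial D$. Since $R$ is a deformation retract of $C$, the restriction $\Map(C,X)\to\Map(R,X)$ is a trivial fibration. So $f$ and $f'$ are homotopic on $C$ relative to $\partial D$.
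\end{proof}

\begin{theorem}\label{thm:hom-bis}
Let $X$ be a homogeneous space of a connected linear algebraic group. The inclusion $\Mor(C,X)\to\Map(C,X)$ is a weak homotopy equivalence onto the union of the components consisting of the maps $f$ such that $p\circ f$ is homotopic to a morphism $C\to Z$.
\end{theorem}

\begin{proof}
Every morphism lies in this union. Proposition \ref{prop:main}(a) with $k=0$ shows that the inclusion is onto on path components. With $k\ge1$, it shows that the inclusion is injective on $\pi_{k-1}$ and surjective on $\pi_k$, for every base point.
\end{proof}

\begin{corollary}\label{cor:hom-bis}
Let $X$ be as in Theorem \ref{thm:hom-bis}.

\textup{(a)} The inclusion $\Mor(C,X)\to\Map(C,X)$ is a weak homotopy equivalence if and only if $C$ is rational or $\pi_1(X)$ is finite.

\textup{(b)} The space $\Mor(\Gm,X)$ has the weak homotopy type of the free loop space of $X$. Its path components correspond bijectively to the conjugacy classes of $\pi_1(X)$.
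\end{corollary}

\begin{proof}
The group $\pi_1(G^\ssu)$ is finite, and stabilizers have finitely many components. So the fibres of $p$ have finite fundamental group, and $\pi_1(X)\to\pi_1(Z)$ is onto with finite kernel. Thus $\pi_1(X)$ is finite if and only if $Z=1$. Moreover, $C$ has the homotopy type of a graph, so every continuous map $C\to Z$ lifts to $X$.

By Theorem \ref{thm:hom-bis}, the inclusion is therefore a weak equivalence if and only if every continuous map $C\to Z$ is homotopic to a morphism. This holds if $Z=1$. If $Z\ne1$, it says that $\mathcal O(C)^\times\to H^1(C,\Z)$ is onto. For $C\subset\A^1$, the units $z-a$ with $a\notin C$ generate $H^1(C,\Z)$. If $\Cbar$ has genus $g>0$, the image has rank at most $|\Sigma|-1$, while $H^1(C,\Z)$ has rank $2g+|\Sigma|-1$. This proves (a). Assertion (b) is the case $C=\Gm$.
\end{proof}

\begin{theorem}\label{thm:spray-bis}
Let $X$ be a smooth variety with a spray. Then $\Mor^0(C,X)\to\Map^0(C,X)$ is a weak homotopy equivalence. In particular, if $X$ is simply connected, then so is $\Mor(C,X)\to\Map(C,X)$.
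\end{theorem}

\begin{proof}
Argue as for Theorem \ref{thm:hom-bis}, using Proposition \ref{prop:main}(b).
\end{proof}

\begin{remark}
The proof also gives approximation in families. Suppose that the $f_x$ in Proposition \ref{prop:main} are already holomorphic and lie over $\psi$. The set $R$ may be chosen to contain any given compact subset of $C$, and the $v_x$ may be chosen arbitrarily small. Hence $(f_x)$ is a limit, uniformly on compact sets, of families of morphisms that agree with it over $\partial D$, each family being of bounded degree.
\end{remark}

\end{document}
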